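# Intersection complexes of arc spaces via duality and the Radon transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an affine spherical $G$-variety over a finite field whose dual group is $\check G$. Sakellaridis and Wang expressed the Radon transform of the IC function of its arc space as a ratio of local $L$-factors. We give a shorter proof, valid for every affine embedding and for non-split $G$. We write the transform as the symmetric algebra of a virtual Frobenius module. A contracting $\mathbb G_m$-action shows that this module is self-dual, so it is determined by its leading term, which we compute by an elementary recursion. The recursion also identifies the weight multiplicities with those of a symplectic representation of $\check G$, without assuming that the representation is minuscule.

## 1. Introduction

### 1.1. The IC function and its Radon transform

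Let $\mathbb F=\mathbb F_q$ have algebraic closure $k$, and put $\mathfrak o=\mathbb F[[t]]$, $F=\mathbb F((t))$. Let $G\supset B=TN$ be a connected reductive $\mathbb F$-group and a Borel subgroup. Let $X$ be an affine spherical variety for a right action of $G$, with open $B$-orbit $X^\circ$ and open $G$-orbit $X^\bullet$.

The arc space of $X$ has a finite-dimensional formal model at each point of $X(\mathfrak o)\cap X^\bullet(F)$. The Frobenius trace on the intersection complex of such a model defines the *IC function* $\Phi_0$ of [BNS]. Its relation to $L$-functions was predicted in [Sa1], and is known from [BFGM] for closures of basic affine spaces and from [BNS] for toric varieties and $L$-monoids. Sakellaridis and Wang [SW] established it under the following hypothesis, which we keep throughout:

> **(T)** $B$ acts simply transitively on $X^\circ$. For each simple root $\alpha$, with minimal parabolic $P_\alpha$ and radical $R(P_\alpha)$, we have $X^\circ P_\alpha/R(P_\alpha)\cong\mathbb G_m\backslash\mathrm{PGL}_2$ over $k$.

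As in [SW, §1.1], we assume that $X^\bullet$ has an eigen-volume form $\omega$, and denote its eigencharacter by $\mathfrak h$. Fix $x_0\in X^\circ(\mathbb F)$, with stabilizer $H$. Put
$$v=q^{-1/2},\qquad \operatorname{len}(\lambda)=\langle\mathfrak h+2\rho,\lambda\rangle$$
for $\lambda$ in the coweight lattice $\check\Lambda$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, and let the geometric Frobenius $\mathrm{Fr}$ act on $\mathbb C(\frac12)$ by $v$.

The normalized Radon transform, written $(\eta\delta)^{1/2}\pi_!\Phi$ in [SW], is
$$\mathcal R\Phi=\sum_{\lambda\in\check\Lambda^{\mathrm{Fr}}}v^{\operatorname{len}\lambda}\Big(\int_{N(F)}\Phi(x_0t^\lambda n)\,dn\Big)e^\lambda,\qquad \operatorname{vol}N(\mathfrak o)=1.\tag{1.1}$$
For a representation $A$ of $\check T\rtimes\langle\mathrm{Fr}\rangle$, put $\operatorname{tr}A=\sum_{\lambda\in\check\Lambda^{\mathrm{Fr}}}\operatorname{tr}(\mathrm{Fr},A_\lambda)e^\lambda$. The formula to be proved is
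$$\mathcal R\Phi_0=\frac{\operatorname{tr}\operatorname{Sym}(V_X^+)}{\operatorname{tr}\operatorname{Sym}(\check{\mathfrak n}(1))}.\tag{1.2}$$

Let $\mathfrak c_X\subset\check\Lambda$ be the monoid dual to the weights of $B$-eigenfunctions in $k[X]$, and $\mathfrak c_X^-$ its antidominant part. Let $\mathcal D$ be the set of *colors*, that is, of $B$-stable prime divisors of $X_k^\bullet$. A color $D$ has a valuation $\nu_D\in\mathfrak c_X$. We write $\lambda\succeq\mu$ if $\lambda-\mu$ is a sum of such valuations.

**Theorem 1.1.1** ([SW, Theorem 1.1.2]; see §5.4). *Suppose that $X$ is the affine closure of $X^\bullet$, and that the $\nu_D$, $D\in\mathcal D$, freely generate $\mathfrak c_X$. Then (1.2) holds for a representation $V_X^+$ with the following properties.*

1. *Its weights lie in $\mathfrak c_X-0$.*
2. *$V_X^+\oplus(V_X^+)^*$ has the same set of weights as a representation of $\check G$.*
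3. *The weight multiplicities of $V_X^+\oplus(V_X^+)^*$ are invariant under the Weyl group $W$.*
4. *Each $\nu_D$ has multiplicity one.*
5. *$V_X^+=\bigoplus_{\mathfrak B^+}\mathbb C(\frac12)$, where $\mathrm{Fr}$ permutes the multiset $\mathfrak B^+$ of weights compatibly with its action on $\check T$.*

For general $X$, let $\mathcal D_{\rm sat}$ be the set of nonzero indecomposable elements of $\mathfrak c_X^-$ that are $\preceq$-minimal in $\mathfrak c_X^-$. Let $V^\theta$ be the irreducible $\check G$-module of lowest weight $\theta$. Frobenius acts on these modules by permuting Mirković–Vilonen cycles.

**Theorem 1.1.2** ([SW, Theorem 1.1.4]; see §5.4). *For every $X$ as above, (1.2) holds with*
$$V_X^+=V^+_{X^\bullet}\oplus\bigoplus_{\theta\in\mathcal D_{\rm sat}}V^\theta\big(\tfrac12\operatorname{len}\theta\big).$$
*Here $V^+_{X^\bullet}=\bigoplus_{\mathfrak B^+}\mathbb C(\frac12)$ depends only on $X^\bullet$. It is the representation of Theorem 1.1.1 for the affine closure of $X^\bullet$, or of a torus cover of $X^\bullet$ to which that theorem applies.*

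The proof gives more than (2) and (3). In §2.2 we recall the $\check G$-module $\rho_X$ predicted in [SW], whose extremal weights are the Weyl translates of the $\nu_D$.

**Theorem 1.1.3** (see §5.4). *As a $\check T$-module, $V^+_{X^\bullet}\oplus(V^+_{X^\bullet})^*$ is the restriction of the symplectic representation $\rho_X$.*

This is proved in [SW] when $\rho_X$ is minuscule. It gives [SW, Conjecture 1.1.1] when $G$ is split and the colors are defined over $\mathbb F$.

### 1.2. Duality in place of semi-smallness

The proof in [SW] compactifies a Zastava space and compares the two intersection complexes, using [BFGM] and a local acyclicity theorem. It then determines the strata and components of a global model, proves semi-smallness, and applies the decomposition theorem. Properties (2) and (3) come from constructing a crystal. We use none of these steps.

Suppose for the moment that the models are equidimensional. For formal reasons, $\mathcal R\Phi_0=\operatorname{tr}\operatorname{Sym}(L-\check{\mathfrak n}(1))$ for some *virtual* representation $L$. We prove two facts about $L$.

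- **It is self-dual.** Its Frobenius eigenvalues are symmetric under $a\mapsto q^{-1}a^{-1}$. The reason is that the Zastava space of $\mathbb A^1$ is a cone in each antidominant degree.
- **It equals $V_X^+$ up to $O(q^{-1})$.** This follows from a recursion satisfied by the Radon transform of every unramified function.

The difference $L-V_X^+$ then has eigenvalues of absolute value both $\le q^{-1}$ and $\ge1$, so it vanishes. In general we add one variable that records the dimensions of components.

Besides standard $\ell$-adic formalism and Lang–Weil, the inputs are the Gindikin–Karpelevich formula, the Mirković–Vilonen theorem, the independence of formal models, and the contraction lemma. They are stated in §3.1, §4.1 and §4.3. The crystal structure and the sheaf-level results of [SW], such as those on nearby cycles, are separate statements that we do not reprove.

### 1.3. Relation to earlier work

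The set $\mathfrak B^+$, the reduction to rank one, and the use of Hecke operators for general embeddings come from [SW]. Zastava spaces originate in [FM] and were adapted to spherical varieties in [GN]. Our coordinates on them imitate [BFN1], and versions with a Satake sheaf inserted at one point appear in [BFN2]. Their comparison with arc spaces is Drinfeld's argument [Dr]. Combining a contraction with Poincaré duality and a degree bound is the method of Kazhdan and Lusztig [KL].

The functional equation of §3.3 is a form of the Casselman–Shalika method [CS, Sa2]. The inversion formula of §3.2 is obtained from asymptotics in [Sa3] and [SW, §1.2]. The orbit decomposition of §3.4 is due to Luna and Vust [LV], and the properties of colors to Luna [Lu]. We prove all of these directly, so the extra assumptions in positive characteristic of [SW, §2.2] are not needed. For the symplectic structure on $\rho_X$, see also [BZSV, Lemma 4.3.17], and see [Bo, §1.1.2] for a recent account.

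### 1.4. Organization and notation

Section 2 treats colors and $\rho_X$. Section 3 studies Radon transforms of arbitrary unramified functions. Section 4 contains the geometry, and Section 5 proves the theorems.

We put $K=G(\mathfrak o)$. We write $\lambda\ge\mu$ if $\lambda-\mu$ is a sum of positive coroots, and $[e^\lambda]A$ for a coefficient of a series $A$. In statements about $\mathbb F$-points, coweights are understood to be fixed by $\mathrm{Fr}$. The *split case* is the one where $G$ is split and all colors are defined over $\mathbb F$. It is reached after a finite extension.

## 2. Spherical varieties and their colors

This section takes place over $k$.

### 2.1. Valuations

For a character $\chi$ of $B$, let $f_\chi(x_0b)=\chi(b)$, so that $\langle\chi,\nu_D\rangle=\operatorname{ord}_Df_\chi$. The ideal of $X-X^\circ$ contains some $f_\xi$, which we fix and may take over $\mathbb F$. Then $X^\circ=\{f_\xi\ne0\}$. Hence the $\chi$ with $f_\chi\in k[X]$ span the character lattice, and $\mathfrak c_X$ is strictly convex.

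A point of $x_0t^\lambda N(F)T(\mathfrak o)$ is said to have *valuation* $\lambda$. An arc in $X(\mathfrak o)\cap X^\circ(F)$ has valuation in $\mathfrak c_X$, and valuation zero exactly when it lies in $X^\circ(\mathfrak o)$.

A subset of $\check\Lambda$ is *bounded below* if every $\chi$ with $f_\chi\in k[X]$ is bounded below on it. Such a set has finite intersection with each $\lambda-\mathfrak c_X$. All our series have support bounded below, so we may multiply them and use induction on their exponents.

**Lemma 2.1.1.** *For each simple root $\alpha$, exactly two colors $D_\alpha^\pm$ meet $X^\circ P_\alpha$, and every color arises in this way. Let $\nu_\alpha^\pm$ be their valuations.*

1. *We have $\nu_\alpha^++\nu_\alpha^-=\check\alpha$ and $\langle\alpha,\nu_\alpha^\pm\rangle=\operatorname{len}\nu_\alpha^\pm=1$.*
2. *For every other color $D$, we have $\langle\alpha,\nu_D\rangle\le0$.*
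3. *For antidominant $\theta$, the point $x_0t^\theta$ is an arc of $X$ if and only if $\theta\in\mathfrak c_X$.*

*Proof.* By (T), the group $H_\alpha=H\cap P_\alpha$ maps isomorphically onto a maximal torus of $\mathrm{PGL}_2$. Its two fixed points on $P_\alpha/B=\mathbb P^1$ give the two colors. The remaining colors are $P_\alpha$-stable, and no color is $G$-stable.

(1) The function $f_\chi$ gives an $H_\alpha$-invariant rational section of a line bundle of degree $\langle\chi,\check\alpha\rangle$ on $\mathbb P^1$. Taking the degree of its divisor proves the first equality. For $\chi=\alpha$ the section is the vector field $z\partial_z$, which has two simple zeros.

Evaluating $\omega$ on a basis of $\mathfrak b$ gives a constant multiple of $f_{\mathfrak h+2\rho}$. On $X^\circ P_\alpha$ its divisor is the degeneracy divisor of $\operatorname{Lie}H_\alpha\to T\mathbb P^1$, which is again that of $z\partial_z$.

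(2) Identify $\mathbb G_m\backslash\mathrm{PGL}_2$ with the rank one idempotent matrices $(a_{ij})$. Then $f_\alpha$ is a multiple of $a_{21}$, and its $P_\alpha$-translates span $a_{12}$, $a_{21}$ and $a_{11}-a_{22}$. Since $(a_{11}-a_{22})^2+4a_{12}a_{21}=1$, the function $f_\alpha$ cannot vanish along a $P_\alpha$-stable divisor.

(3) Necessity is clear. Every $T$-weight $\mu$ of $k[X]$ lies below the weight $\chi$ of some $B$-eigenfunction. For $\theta\in\mathfrak c_X^-$ this gives $\langle\mu,\theta\rangle\ge\langle\chi,\theta\rangle\ge0$. ∎

### 2.2. The representation $\rho_X$

Give $\mathbb Z^{\mathcal D}$ the simple coroots $\check\alpha=D_\alpha^++D_\alpha^-$, and pull back the simple roots along $D\mapsto\nu_D$. This is a based root datum with the Cartan matrix of $G$. It defines a group $\check G'$ with weight lattice $\mathbb Z^{\mathcal D}$, and a homomorphism $\check G\to\check G'$. On $\mathbb Z^{\mathcal D}$, the function $\operatorname{len}$ is the sum of the coordinates.

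For each $W$-orbit in $W\mathcal D\subset\mathbb Z^{\mathcal D}$, take the irreducible $\check G'$-module with that orbit of extremal weights. Let $V$ be their direct sum and $\rho_X$ its restriction to $\check G$. Since $s_\alpha D_\alpha^\pm=-D_\alpha^\mp$, the module $V$ is self-dual. Put $\Delta=\prod_{\check\alpha>0}(1-e^{\check\alpha})$.

**Proposition 2.2.1.** *The module $V$ is symplectic, and $V=V^+\oplus V^-$ where $V^\pm$ has weights in $\pm(\mathbb N^{\mathcal D}-0)$. Each color has multiplicity one. Moreover:*

1. *$\operatorname{ch}V^+-e^{D_\alpha^+}-e^{D_\alpha^-}$ is $s_\alpha$-invariant for every simple $\alpha$;*
2. *$\Delta\cdot\operatorname{ch}V^+$ has no antidominant term.*

*Proof.* Choose extremal vectors $\varepsilon_{\pm D}$ of weights $\pm D$ in the corresponding summands. Put
$$V^+=\sum_DU(\check{\mathfrak n})\varepsilon_D,\qquad V^-=\sum_DU(\check{\mathfrak n}^-)\varepsilon_{-D}.$$
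Let $\mathsf e_\alpha,\mathsf f_\alpha$ be Chevalley generators. By Lemma 2.1.1, $\mathsf f_\alpha\varepsilon_D=0$ unless $D=D_\alpha^\pm$, in which case it is a multiple of $\varepsilon_{-D_\alpha^\mp}$. Symmetrically, each $\mathsf e_\beta\varepsilon_{-D}$ lies in $V^+$. Commuting $\mathsf f_\alpha$ past $U(\check{\mathfrak n})$ now shows that
$$V^+\oplus\mathbb C\varepsilon_{-D_\alpha^+}\oplus\mathbb C\varepsilon_{-D_\alpha^-}\quad\text{is stable under }\mathsf e_\alpha\text{ and }\mathsf f_\alpha.\tag{2.1}$$
By this and its mirror image, $V^++V^-$ is a submodule, hence equals $V$. The assertions on weights and multiplicities follow, and (2.1) gives (1). We call the weights of $V^+$ positive and those of $V^-$ negative.

Summands that are not self-dual occur in dual pairs. If the summand containing $\varepsilon_D$ is self-dual, then $D$ lies in the rational span of the coroots, so $\langle2\rho,D\rangle=\operatorname{len}D=1$. As this is odd, the summand is symplectic [Bou, VIII, §7.5].

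It suffices to prove (2) for each irreducible summand $M=M^+\oplus M^-$. Let $\theta$ be antidominant. We may assume that $\theta\ge\mu$ for some positive weight $\mu$ of $M$. Then $\operatorname{len}$ is positive on all of $W\theta$. The average of $\operatorname{len}$ over a $W$-orbit depends only on the class modulo coroots. Hence every orbit of weights of $M$ contains a positive weight.

By (2.1), a simple reflection can make a positive weight negative only if that weight is a color. A color occurring in $M$ is extremal in $M$, by multiplicity one. So all negative weights of $M$ are extremal.

Every negative weight $\mu$ satisfies $\langle\alpha,\mu\rangle\ge-1$ for all simple $\alpha$. Otherwise $\mu+\check\alpha$ would be a non-extremal weight, hence positive. It would have length at most $1$, so it would be a color and therefore extremal.

Now $\Delta=\sum_w\operatorname{sgn}(w)e^{\check\rho-w\check\rho}$. For $w\ne1$ some simple $\alpha$ has $\langle\alpha,\check\rho-w\check\rho\rangle\ge2$. Therefore
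$$[e^\theta](\Delta\operatorname{ch}M^-)=\dim M^-_\theta=0.$$
Weyl's character formula gives $[e^\theta](\Delta\operatorname{ch}M)=0$ as well, because the lowest weight of $M$ is negative. Subtracting proves (2). ∎

Let $\chi^+\in\mathbb Z[\check\Lambda]$ be the image of $\operatorname{ch}V^+$. It inherits (1) and (2).

## 3. The Radon transform

In this section we show that the Radon transform of an unramified function satisfies a universal recursion.

### 3.1. Two classical formulas

Let $\mathsf S^\lambda=N(F)t^\lambda K/K$. A function $f$ on $G(F)/K$ is *admissible* if it has finite support on each $\mathsf S^\lambda$, and vanishes there for $\lambda$ outside a set that is bounded below. Put
$$\hat f=\sum_\lambda v^{\langle2\rho,\lambda\rangle}\Big(\sum_{g\in\mathsf S^\lambda}f(g)\Big)e^\lambda.$$
For $h$ in the spherical Hecke algebra, $\hat h$ is the Satake transform, and the Iwasawa decomposition gives $\widehat{f*h}=\hat f\,\hat h$.

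**Gindikin–Karpelevich** [La, Ca, Lai]. The characteristic function of $N^-(F)K/K$ has transform
$$c:=\operatorname{tr}\operatorname{Sym}(\check{\mathfrak n})\big/\operatorname{tr}\operatorname{Sym}(\check{\mathfrak n}(1)).\tag{3.1}$$
In the split case, $c=\prod_{\check\alpha>0}(1-v^2e^{\check\alpha})/(1-e^{\check\alpha})$.

**Mirković–Vilonen** [MV, §3], [Zh, §5.3]. Let $\overline{\mathrm{Gr}}^\kappa$ be the Schubert variety of $t^\kappa$, and $\mathrm{ic}_\kappa$ its IC trace function, normalized to be $1$ on the open orbit. For antidominant $\kappa$, the function $h_\kappa=v^{-\langle2\rho,\kappa\rangle}\mathrm{ic}_\kappa$ satisfies
$$\hat h_\kappa=\operatorname{tr}V^\kappa.\tag{3.2}$$

Call a function $\Phi$ on $X^\bullet(F)$ admissible if it is $K$-invariant and its support is relatively compact in $X(F)$. Then $f(g)=\Phi(x_0g)$ is admissible, because $N$-orbits in an affine variety are closed. The series $\mathcal R\Phi$ is obtained from $\hat f$ by substituting $e^\lambda\mapsto v^{\langle\mathfrak h,\lambda\rangle}e^\lambda$. Since $\mathrm{ic}_{-\kappa}(g)=\mathrm{ic}_\kappa(g^{-1})$, we get
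$$\mathcal R(T_\kappa\Phi)=\operatorname{tr}V^\kappa\cdot\mathcal R\Phi,\quad\text{where}\quad T_\kappa\Phi(x)=v^{-\operatorname{len}\kappa}\sum_{g\in G(F)/K}\mathrm{ic}_{-\kappa}(g)\,\Phi(xg).\tag{3.3}$$

### 3.2. Inversion at antidominant coweights

Let $I\subset K$ be the preimage of $B(\mathbb F)$. We have $I=N_1^-B(\mathfrak o)=B(\mathfrak o)N_1^-$, where $N_1^-=I\cap N^-(\mathfrak o)$.

**Proposition 3.2.1.** *Let $f$ be admissible and left invariant under $I$ or under $H(\mathfrak o)$. For antidominant $\theta$,*
$$v^{\langle2\rho,\theta\rangle}f(t^\theta)=[e^\theta](\hat f/c).$$
*In particular, for admissible $\Phi$,*
$$v^{\operatorname{len}\theta}\,\Phi(x_0t^\theta)=[e^\theta](\mathcal R\Phi/c).\tag{3.4}$$

*Proof.* The group $B(\mathfrak o)$ fixes $t^\theta K$ and preserves each $\mathsf S^\lambda$. Averaging over it therefore changes neither side. Since $x_0I\subset X^\circ(\mathfrak o)=x_0B(\mathfrak o)$, we have $I=(I\cap H(\mathfrak o))B(\mathfrak o)$. So the $B(\mathfrak o)$-average of an $H(\mathfrak o)$-invariant function is its $I$-average, and we may assume that $f$ is $I$-invariant.

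The orbit $O_\mu=It^\mu K/K$ meets $\mathsf S^\mu$, and by (3.1) it meets $\mathsf S^\lambda$ only if $\lambda\ge\mu$. By triangularity, $f\mapsto\hat f$ is a bijection from admissible $I$-invariant functions to series. Given an antidominant $\kappa$, define an $I$-invariant $f'$ by $\hat f'=v^{\langle2\rho,\kappa\rangle}e^\kappa\hat f$. As $t^\kappa N_1^-t^{-\kappa}\subset I$,
$$\int_If'(t^\kappa ig)\,di=\int_{B(\mathfrak o)}f'(t^\kappa bg)\,db$$
for the probability Haar measures. As a function of $g$, the left side is $I$-invariant and the right side has transform $\hat f$. Both therefore equal $f(g)$, and $f(t^\theta)=f'(t^{\theta+\kappa})$.

It remains to prove the formula for $f'$ at $\theta+\kappa$, for one $\kappa$ of our choice. Only the orbits $O_{\mu+\kappa}$ with $\mu\le\theta$ contribute, and $\mu$ ranges over a finite set independent of $\kappa$. As $\kappa$ moves deep into the antidominant chamber, the sets
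$$t^{-\mu-\kappa}O_{\mu+\kappa}=t^{-\mu-\kappa}N_1^-t^{\mu+\kappa}K/K$$
exhaust $N^-(F)K/K$. By (3.1), the transform of $1_{O_{\mu+\kappa}}$ eventually agrees with $v^{\langle2\rho,\mu+\kappa\rangle}e^{\mu+\kappa}c$ in all degrees $\le\theta+\kappa$. The formula then holds for each of these orbits. ∎

### 3.3. The functional equation

**Proposition 3.3.1.** *In the split case, put*
$$Z_\alpha=\frac{1-v^2e^{\check\alpha}}{(1-ve^{\nu_\alpha^+})(1-ve^{\nu_\alpha^-})}.$$
*For every admissible $\Phi$ and simple root $\alpha$, the series $\mathcal R\Phi/Z_\alpha$ is $s_\alpha$-invariant.*

*Proof.* Let $U$ be the unipotent radical of $P_\alpha$, and $M=P_\alpha/U$. The function $m\mapsto\int_{U(F)}\Phi(x_0mu)\,du$ lives on $H_\alpha(F)\backslash M(F)/M(\mathfrak o)$. Let $\mathcal R_M$ be defined as in (1.1), with $N/U$ in place of $N$. Then $\mathcal R\Phi$ is a coefficientwise finite combination of the series $\mathcal R_M1_O$, for double cosets $O$. It suffices to show that each of them lies in $Z_\alpha\cdot\mathbb C[\check\Lambda]^{s_\alpha}$.

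First take $O_0=H_\alpha(F)M(\mathfrak o)$. The points of $O_0/M(\mathfrak o)\cong\mathbb Z$ correspond to the arcs $z=t^j$ in $\mathbb G_m\backslash\mathbb P^1$. For $j\neq0$, such an arc meets one of the two colors to order $|j|$. Hence
$$\mathcal R_M1_{O_0}=1+\sum_{j\ge1}v^j\big(e^{j\nu_\alpha^+}+e^{j\nu_\alpha^-}\big)=Z_\alpha.$$

Next map $M(F)/M(\mathfrak o)$ to the tree of $\mathrm{PGL}_2(F)$. The group $H_\alpha(F)$ acts transitively on the vertices of an apartment $\mathcal A$ through the base vertex $o$. We use induction on the distance $d$ from $O$ to $\mathcal A$.

Choose $g\in O$ at distance $d$ from $o$, and let $C=M(\mathfrak o)gM(\mathfrak o)$. Then $C/M(\mathfrak o)$ is identified with the sphere of radius $d$ about $o$. The points of this sphere at distance $d$ from $\mathcal A$ form one $H_\alpha(\mathfrak o)$-orbit. Thus $1_{O_0}*1_C$ is a positive multiple of $1_O$, plus finitely many terms closer to $\mathcal A$. Its transform lies in $Z_\alpha\cdot\mathbb C[\check\Lambda]^{s_\alpha}$, by the Satake isomorphism for $M$ and the equality $\operatorname{len}\check\alpha=2$. ∎

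### 3.4. The recursion and its consequences

Stay in the split case, and write $\mathcal R\Phi=\sum A_\lambda e^\lambda$. If $\lambda$ is not antidominant, choose a simple $\alpha$ with $\langle\alpha,\lambda\rangle>0$, and equate the coefficients of $\mathcal R\Phi/Z_\alpha$ at $\lambda$ and at $s_\alpha\lambda\prec\lambda$. If $\lambda$ is antidominant, use (3.4). This gives
$$A_\lambda=\sum_{\mu\prec\lambda}p_{\lambda\mu}(v)A_\mu+\begin{cases}v^{\operatorname{len}\lambda}\Phi(x_0t^\lambda)&\text{if $\lambda$ is antidominant,}\\0&\text{otherwise.}\end{cases}\tag{3.5}$$
The polynomials $p_{\lambda\mu}\in\mathbb Z[v]$ do not depend on $\Phi$, and do not change when $\mathbb F$ is extended.

**Proposition 3.4.1.** *For general $G$, the points $x_0t^\theta$ with $\theta\in\check\Lambda^{\mathrm{Fr}}$ antidominant form a set of representatives for $X^\bullet(F)/K$.*

*Proof.* *Generic translates.* Let $x=x_0t^\theta$ with $\theta$ antidominant, and $\mathfrak o'=k[[t]]$. For $g=nb\in N^-(\mathfrak o')B(\mathfrak o')$, the element $n'=t^\theta nt^{-\theta}$ is integral, and $n'(0)$ is an algebraic function of $g(0)$. The condition $x_0n'(0)\in X^\circ$ defines an open subset $\Omega_\theta\subset G_k$ containing $B$.

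If $g(0)\in\Omega_\theta$, then $x_0n'=x_0b'$ with $b'\in B(\mathfrak o')$. Consequently
$$xg=xb'',\qquad b''=(t^{-\theta}b't^\theta)\,b\in B(\mathfrak o').\tag{3.6}$$
If moreover $g(0)\in B$, then $b''(0)=g(0)$. By (3.6), a generic translate of $x$ has valuation $\theta$. So different $\theta$ give different $G(\mathfrak o')$-orbits.

*The split case.* A $K$-orbit $O$ is compact and open in $X^\bullet(F)$. It therefore meets $X^\circ(F)$, and $\mathcal R1_O\ne0$. By (3.5) it contains some $x_0t^\theta$.

*Descent.* Let $\Gamma\subset G(k)$ be the image of the stabilizer of $x$ in $G(\mathfrak o')$. It is a closed subgroup. By (3.6), $\Gamma\cap B=1$ and $\Gamma B\supset\Omega_\theta$. Thus $\Gamma$ has a dense orbit with trivial stabilizer in $G/B$, so it is connected.

Given $x'\in X^\bullet(F)$, the split case gives $x'=xg$ with $x=x_0t^\theta$ and $g\in G(\mathfrak o')$. By uniqueness, $\theta$ is fixed by Frobenius. Lang's theorem for $\Gamma$ lets us choose $g$ with $g(0)\in G(\mathbb F)$. After translating $x'$ by $g(0)^{-1}$, we may take $g(0)=1$. Then $x'=xb''$ by (3.6), and $b''$ is unique, hence lies in $B(\mathfrak o)$. ∎

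Put $\phi_\theta=v^{-\operatorname{len}\theta}1_{x_0t^\theta K}$. Since $G\to X^\bullet$ is smooth, $X^\bullet(\mathfrak o')$ is a single orbit, so $\phi_0=1_{X^\bullet(\mathfrak o)}$.

**Corollary 3.4.2.**

1. *$\mathcal R\phi_\theta$ is $e^\theta$ plus terms with exponents $\lambda\succ\theta$.*
2. *In the split case, the coefficients of $\mathcal R\phi_0$ are polynomials in $v$, unchanged by extension of $\mathbb F$, and $\mathcal R\phi_0\equiv1+v\chi^+\pmod{v^2}$.*

*Proof.* The support condition in (1) can be checked after extending $\mathbb F$, where it follows from (3.5). The coefficient of $e^\theta$ is given by (3.4).

Polynomiality in (2) also follows from (3.5). Modulo $v^2$, we have $c^{-1}\equiv\Delta$ and $Z_\alpha^{-1}\equiv1-ve^{\nu_\alpha^+}-ve^{\nu_\alpha^-}$. The only antidominant term of $\Delta$ is $1$. So Proposition 2.2.1 says that $1+v\chi^+$ solves the recursion for $\phi_0$ modulo $v^2$, and that solution is unique. ∎

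## 4. Models for the arc space

We now construct explicit models on which $\mathbb G_m$ acts by contraction.

### 4.1. The graded IC function

For a scheme $Y$ of finite type over $\mathbb F$, let $\mathrm{IC}^d_Y$ be the sum of the intersection complexes of its $d$-dimensional components. Each is normalized to be constant in degree $0$ on a dense open set. The sheaf $\mathcal H^i(\mathrm{IC}_Y^d)$ has weights $\le i$, and for $i>0$ its support has dimension $<d-i$ [BBD]. For $y\in Y(\mathbb F)$, put
$$J_{Y,y}(z)=\sum_d\operatorname{tr}(\mathrm{Fr},\mathrm{IC}^d_{Y,y})\,z^{\dim T_yY-d}.$$
The exponent is the embedding codimension of a component; compare [CFD].

We use the following fact, established in the proof of [BNS, Proposition 1.2]. If $\hat Y_y\times\hat{\mathbb A}^\infty\cong\hat Y'_{y'}\times\hat{\mathbb A}^\infty$, then $Y\times\mathbb A^a$ and $Y'\times\mathbb A^{a'}$ have a common pointed étale neighborhood for some $a,a'$. Hence $J_{Y,y}$ depends only on $\hat Y_y\times\hat{\mathbb A}^\infty$. By the Künneth formula, $J$ is multiplicative in products, and Weil restriction from $\mathbb F_{q^n}$ replaces $J(z)$ by $J(z^n)$.

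Let $\gamma\in X(\mathfrak o)\cap X^\bullet(F)$, and let $\mathrm{Def}_\gamma$ be its formal neighborhood in the arc space. A *formal model* at $\gamma$ is a pair $(Y,y)$ with $\mathrm{Def}_\gamma\cong\hat Y_y\times\hat{\mathbb A}^\infty$. The tangent space $T_\gamma=\operatorname{Hom}_{\mathfrak o}(\gamma^*\Omega_X,\mathfrak o)$ of $\mathrm{Def}_\gamma$ is a lattice in the tangent space of $X_F$. Let $j(\gamma)$ be the order of $\omega$ on a basis of this lattice. With a new variable $u$, define
$$\Psi(\gamma)=z^{j(\gamma)}J_{Y,y}(z),\qquad z=u/v.$$
Extended by zero, $\Psi$ is an admissible function with values in $\mathbb C[u^{\pm1}]$. It equals $1$ on $X^\bullet(\mathfrak o)$, and setting $u=v$ gives $\Phi_0$.

### 4.2. Zastava spaces on the affine line

Let $B_1=\ker(B[[t^{-1}]]\to B)$, an affine scheme. For $\lambda\in\check\Lambda$ and antidominant $\kappa$, define
$$\mathcal Y^\lambda_\kappa=\big\{(b,g)\in B_1\times\overline{\mathrm{Gr}}^{-\kappa}\ :\ y:=x_0t^\lambda b\in X[t,t^{-1}],\ \ yg\in X[[t]]\big\}.$$
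The conditions are imposed on $R$-points for all rings $R$. For $\kappa=0$ this is the Zastava space
$$\mathcal Y^\lambda=X[t]\cap x_0t^\lambda B_1.$$

Embed $X$ in a $G$-module. The pole of $y$ at $\infty$ is bounded in terms of $\lambda$, and its pole at $0$ in terms of $\kappa$. Laurent polynomial maps $y$ with these bounds form an affine scheme of finite type. Inside it, the condition $t^{-\langle\xi,\lambda\rangle}f_\xi(y)\in1+t^{-1}R[t^{-1}]$ is closed and determines $b\in B(R((t^{-1})))$. The further condition $b\in B_1$ is closed too. So $\mathcal Y_\kappa^\lambda$ is projective over a closed subscheme $\mathcal B\subset B_1$ of finite type.

On $\mathcal Y^\lambda_\kappa$ we use the graded complex
$$\mathcal K=\bigoplus_d\mathrm{IC}^d(\tfrac d2)\,u^{\operatorname{len}(\lambda-\kappa)-d}.$$
For a closed point $\mathfrak p\in\mathbb A^1$, let $\mathfrak o_{\mathfrak p}\subset F_{\mathfrak p}$ be the completions. Let $\Psi_{\mathfrak p}$ be the function $\Psi$ formed over the residue field, with variable $u^{\deg\mathfrak p}$. Write $N_n\lambda=\lambda+\mathrm{Fr}\lambda+\dots+\mathrm{Fr}^{n-1}\lambda$.

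**Proposition 4.2.1.** *The set $\bigsqcup_\lambda\mathcal Y^\lambda_\kappa(\mathbb F)$ is identified with the following data, modulo $\prod_{\mathfrak p}B(\mathfrak o_{\mathfrak p})$: a point $g\in\overline{\mathrm{Gr}}^{-\kappa}(\mathbb F)$, and points $y_{\mathfrak p}\in X^\circ(F_{\mathfrak p})$ of valuations $\lambda_{\mathfrak p}$, almost all zero, such that*
$$\gamma_0:=y_0g\quad\text{and}\quad\gamma_{\mathfrak p}:=y_{\mathfrak p}\ \ (\mathfrak p\ne0)$$
*are arcs of $X$. The degree is $\lambda=\sum N_{\deg\mathfrak p}\lambda_{\mathfrak p}$. At such a point,*
$$\operatorname{tr}(\mathrm{Fr},\mathcal K)=v^{\operatorname{len}(\lambda-\kappa)}\,\mathrm{ic}_{-\kappa}(g)\prod_{\mathfrak p}\Psi_{\mathfrak p}(\gamma_{\mathfrak p}).\tag{4.1}$$

Here $b\in B(\mathfrak o_0)$ acts by $(y_0b,b^{-1}g)$, and $\gamma_0$ is defined up to $K$.

*Proof.* Let $R$ be a local Artinian $\mathbb F$-algebra with residue field $\mathbb F$, and $R(t)=R\otimes\mathbb F(t)$. We have
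$$B\big(R((t^{-1}))\big)=\bigsqcup_\lambda t^\lambda B_1(R)\,B(R[t]),$$
with unique factorization, and
$$B(R(t))/B(R[t])={\prod_{\mathfrak p}}'B(R\otimes F_{\mathfrak p})/B(R\otimes\mathfrak o_{\mathfrak p}).$$
For split $B$, filtering $B$ and $R$ reduces both statements to $\mathbb G_a$ and $\mathbb G_m$ over a field. There they amount to polar parts, partial fractions and unique factorization. Uniqueness in the first statement gives descent to $\mathbb F$.

The first statement identifies $\bigsqcup_\lambda\mathcal Y_\kappa^\lambda(R)$ with the pairs $(y,g)$, $y\in X^\circ(R(t))$, that satisfy the integrality conditions, modulo $B(R[t])$. The second then gives the asserted description, and gives it for $R$-points.

Fix an $\mathbb F$-point $\mathbf y$, and a finite set $\Sigma\ni0$ outside which $\lambda_{\mathfrak p}=0$. Choose a lift of the formal neighborhood of $g$ to the loop group. Then $(y_0,g)\mapsto(y_0g,g)$ identifies the deformations of $(y_0,g)$ with those of $\gamma_0$ and $g$ separately. By the description of $R$-points, the map
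$$(\overline{\mathrm{Gr}}^{-\kappa})^\wedge_g\times\prod_{\mathfrak p\in\Sigma}\operatorname{Res}\mathrm{Def}_{\gamma_{\mathfrak p}}\longrightarrow(\mathcal Y_\kappa^\lambda)^\wedge_{\mathbf y}$$
is a torsor under the formal group of $\prod_\Sigma B(\mathfrak o_{\mathfrak p})$. Here $\operatorname{Res}$ is Weil restriction to $\mathbb F$. This group is formally smooth and isomorphic to $\hat{\mathbb A}^\infty$ as a formal scheme, so the torsor is trivial. Hence $J$ at $\mathbf y$ is the product of the $J$'s of the factors on the left.

It remains to compute the tangent dimension. On a basis of the lattice $y_{\mathfrak p}\mathfrak b(\mathfrak o_{\mathfrak p})$, the form $\omega$ has order $\operatorname{len}\lambda_{\mathfrak p}$. So a point $\mathfrak p\ne0$ contributes $\deg\mathfrak p\cdot(\operatorname{len}\lambda_{\mathfrak p}-j(\gamma_{\mathfrak p}))$.

At $0$, the first-order deformations of $(y_0,g)$ form an extension of $T_g\overline{\mathrm{Gr}}^{-\kappa}$ by the lattice $T_{\gamma_0}g^{-1}$. On this lattice $\omega$ has order $j(\gamma_0)+\langle\mathfrak h,\kappa\rangle$. For large $m$, the subspace $t^m\mathfrak b(\mathfrak o)$ does not move $g$, so the dimension of the quotient by $\mathfrak b(\mathfrak o)$ is again computed by the relative index of two lattices. Altogether,
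$$\dim T_{\mathbf y}\mathcal Y_\kappa^\lambda=\dim T_g\overline{\mathrm{Gr}}^{-\kappa}+\operatorname{len}\lambda-\langle\mathfrak h,\kappa\rangle-\sum_{\mathfrak p}\deg\mathfrak p\cdot j(\gamma_{\mathfrak p}).$$
The left side of (4.1) equals $v^lz^{\,l-\dim T_{\mathbf y}}J_{\mathbf y}(z)$ with $l=\operatorname{len}(\lambda-\kappa)$. Substituting, and using $\dim\overline{\mathrm{Gr}}^{-\kappa}=-\langle2\rho,\kappa\rangle$, gives (4.1). ∎

The *central fiber* $\mathsf Y^\lambda\subset\mathcal Y^\lambda$ is the closed subscheme where $f_\xi(y)=t^{\langle\xi,\lambda\rangle}$. Its points are the arcs of valuation $\lambda$ modulo $B(\mathfrak o)$. Let $\mathsf Y^{\lambda,0}$ be the open subset where $y(0)\in X^\bullet$. Then
$$[e^\lambda]\mathcal R\Psi=\operatorname{tr}\big(\mathrm{Fr},R\Gamma_c(\mathsf Y^\lambda_k,\mathcal K)\big),\qquad[e^\lambda]\mathcal R\phi_0=v^{\operatorname{len}\lambda}\,\#\mathsf Y^{\lambda,0}(\mathbb F).\tag{4.2}$$

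### 4.3. The contraction principle

We use the following standard lemma ([KL, Lemma 4.5], [Br, Lemma 6]). Suppose a $\mathbb G_m$-action on an affine scheme $\mathcal B$ of finite type extends to $\mathbb A^1$, with $0$ acting as a constant map to a point $o$. Then $R\Gamma(\mathcal B,\mathcal F)\to\mathcal F_o$ is an isomorphism for every equivariant constructible complex $\mathcal F$.

**Proposition 4.3.1.** *Let $\theta$ and $\kappa$ be antidominant, and let $Z\subset\mathcal Y^\theta_\kappa$ be the fiber over $b=1$. Over $k$, restriction gives $R\Gamma(\mathcal Y_\kappa^\theta,\mathcal K)\cong R\Gamma(Z,\mathcal K)$.*

*Proof.* Let $a\in\mathbb G_m$ act by $(y,g)\mapsto\big(y(t/a)a^\theta,\ a^{-\theta}g(t/a)\big)$. On $B_1$ this is $b(t)\mapsto a^{-\theta}b(t/a)a^\theta$. The coefficient of $t^{-i}$, $i\geq1$, has weight $i$ in the torus and weight $i-\langle\alpha,\theta\rangle$ in the root group of $\alpha>0$. These weights are positive, so $\mathcal B$ contracts to $1$. Apply the lemma to the direct image of $\mathcal K$ on $\mathcal B$, and use proper base change. ∎

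From now on we repeat all constructions over every $\mathbb F_{q^n}$, with $v=q^{-n/2}$. A series is $O(v^m)$ if each coefficient is bounded by a constant times $v^m$. Here $n$ ranges over the integers for which the coweights involved are fixed by $\mathrm{Fr}^n$.

**Proposition 4.3.2.** *For $\theta\in\mathfrak c_X^--0$,*
$$v^{\operatorname{len}\theta}\Psi(x_0t^\theta)=\begin{cases}v\,u^{\operatorname{len}\theta-1}&\text{if }\theta\in\mathcal D_{\rm sat},\\O(v^2)&\text{otherwise.}\end{cases}$$

*Proof.* By (4.1), the left side is the trace on $\mathcal K$ at the vertex $x_0t^\theta$ of the cone $\mathcal Y^\theta$. Translation of $t$ gives a $\mathbb G_a$-action on $\mathcal Y^\theta$. The orbit of the vertex is the smooth closed curve $C=\{x_0(t-a)^\theta\}$. Every irreducible component is stable under $\mathbb G_m$ and $\mathbb G_a$, so it contains $C$.

We claim that $\mathcal Y^\theta_{\rm red}=C$ exactly when $\theta\in\mathcal D_{\rm sat}$. A $k$-point of $\mathcal Y^\theta$ is a family of arcs, indexed by $a\in k$, with valuations $\lambda_a$ summing to $\theta$. By Lemma 2.1.1(3) and §3.4, the arc at $a$ lies in the orbit of some $\theta_a\in\mathfrak c_X^-$, and $\lambda_a\succeq\theta_a$.

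If $\theta\in\mathcal D_{\rm sat}$, then only one $\lambda_a$ is nonzero, and $\lambda_a=\theta_a=\theta$. Since $[e^\theta]\mathcal R\phi_\theta=1$, the point lies on $C$. If $\theta\notin\mathcal D_{\rm sat}$, then $\theta$ is a sum of at least two nonzero terms, each in $\mathfrak c_X^-$ or of the form $\nu_D$; note that no $\nu_D$ is antidominant. Each term is the valuation of an arc. Placing these arcs at distinct points gives a point outside $C$. This proves the claim, and with it the first case.

In the second case every component has dimension $d\ge2$. The stalks of its intersection complex are isomorphic along $C$, so the support condition places them in degrees $\le d-2$. After the twist $(\frac d2)$, their weights are at most $-2$. ∎

## 5. Duality and the proof of the main theorems

### 5.1. Virtual representations

Consider $\check\Lambda\times\mathbb Z$-graded vector spaces $A$, with the second grading recorded by $u$. We require each $A_\lambda$ to be finite-dimensional and the support to be bounded below. We also require an automorphism $\mathrm{Fr}$ carrying $A_{\lambda,m}$ to $A_{\mathrm{Fr}\lambda,m}$. Form their Grothendieck ring, one Frobenius orbit of coweights at a time. A class is determined by the traces $\operatorname{tr}_nA$ of $\mathrm{Fr}^n$, $n\ge1$. It is $O(v^m)$ exactly when its eigenvalues, after cancellation, have absolute value at most $q^{-m/2}$.

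By induction on degree, $\operatorname{Sym}$ is an isomorphism from the additive group of classes supported on $\mathfrak c_X-0$ to the multiplicative group of $1$ plus such classes. Setting $N_n(e^\lambda u^m)=e^{N_n\lambda}u^{nm}$, we have the usual identity
$$\log\operatorname{tr}\operatorname{Sym}A=\sum_{n\ge1}\tfrac1nN_n(\operatorname{tr}_nA).$$
Since $\sum_{\deg\mathfrak p\mid n}\deg\mathfrak p=q^n$, it implies
$$\prod_{\mathfrak p\in\mathbb A^1}N_{\deg\mathfrak p}\big(\operatorname{tr}_{\deg\mathfrak p}\operatorname{Sym}A\big)=\operatorname{tr}\operatorname{Sym}(A(-1)).\tag{5.1}$$

Let $\mathbb D$ replace each graded piece by its contragredient, keeping both gradings. It is a ring involution commuting with $\operatorname{Sym}$. It fixes $\check{\mathfrak n}$ and all permutation representations, since on these Frobenius acts by an integer matrix of finite order.

As $\mathsf Y^0$ is a point, there is a unique class $L$ supported on $\mathfrak c_X-0$ such that
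$$\sum_\lambda\big[R\Gamma_c(\mathsf Y_k^\lambda,\mathcal K)\big]=\operatorname{Sym}\big(L-\check{\mathfrak n}(1)\big).$$
By (4.2) and (3.1), over every finite extension of $\mathbb F$,
$$\mathcal R\Psi=\operatorname{tr}\operatorname{Sym}(L-\check{\mathfrak n}(1)),\qquad\mathcal R\Psi/c=\operatorname{tr}\operatorname{Sym}(L-\check{\mathfrak n}).\tag{5.2}$$

### 5.2. Self-duality

**Proposition 5.2.1.** *We have $L=(\mathbb DL)(1)$.*

*Proof.* Let $\kappa$ be antidominant and fixed by Frobenius. Sum (4.1) over all rational points, weighted by $e^\lambda$. The result is an Euler product whose factor at $0$ is $\mathcal R(T_\kappa\Psi)$, and whose other factors are the transforms of the $\Psi_{\mathfrak p}$. By (3.3), (5.1) and the trace formula over all extensions,
$$\sum_\lambda\big[R\Gamma_c(\mathcal Y^\lambda_\kappa,\mathcal K)\big]=V^\kappa\cdot\operatorname{Sym}\big(L(-1)-\check{\mathfrak n}\big).$$
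Each $\mathrm{IC}^d(\frac d2)$ is Verdier self-dual up to the even shift $[2d]$. Applying $\mathbb D$ therefore gives
$$\sum_\lambda\big[R\Gamma(\mathcal Y^\lambda_\kappa,\mathcal K)\big]=V^\kappa\cdot\operatorname{Sym}\big((\mathbb DL)(1)-\check{\mathfrak n}\big).$$

For antidominant $\theta$, Proposition 4.3.1 computes the term of degree $\theta$ on the projective fiber $Z$. By (4.1), (3.4) and (5.2), the trace there is
$$v^{\operatorname{len}\theta}\,T_\kappa\Psi(x_0t^\theta)=[e^\theta]\operatorname{tr}\big(V^\kappa\cdot\operatorname{Sym}(L-\check{\mathfrak n})\big).$$
Thus $V^\kappa\cdot A$ vanishes in all antidominant degrees, where
$$A=\operatorname{Sym}(L-\check{\mathfrak n})-\operatorname{Sym}\big((\mathbb DL)(1)-\check{\mathfrak n}\big).$$

Suppose $A\ne0$, and choose $\lambda$ minimal for $\le$ with $A_\lambda\ne0$. Take $\kappa=-2m\check\rho$ with $m$ so large that $\lambda+\kappa$ is antidominant. Then $(V^\kappa\cdot A)_{\lambda+\kappa}=A_\lambda\neq0$, a contradiction. So $A=0$, and the claim follows because $\operatorname{Sym}$ is injective. ∎

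### 5.3. The leading term

Apply Lang–Weil to (4.2) and Corollary 3.4.2(2), over the extensions where we are in the split case. For $\lambda\ne0$ it shows that
$$\dim\mathsf Y^{\lambda,0}\le\tfrac12(\operatorname{len}\lambda-1),$$
and that exactly $[e^\lambda]\chi^+$ geometric components attain this bound. Let $\mathfrak B^+$ be the finite set of all these components. It is graded by $\lambda$ and permuted by Frobenius. Define
$$V^+_{X^\bullet}=\bigoplus_{\mathfrak B^+}\mathbb C(\tfrac12).$$
Its $\check T$-character is $\chi^+$. Lang–Weil, now over all extensions, gives
$$\mathcal R\phi_0=1+\operatorname{tr}V^+_{X^\bullet}+O(v^2).\tag{5.3}$$

**Lemma 5.3.1.** *For antidominant $\theta$, we have $\mathcal R\phi_\theta=\operatorname{tr}V^\theta+O(v)$.*

*Proof.* By Proposition 3.4.1, (3.3) and (3.4),
$$T_\theta\phi_0=\sum_{\theta'}m_{\theta'}\phi_{\theta'},\qquad m_{\theta'}=[e^{\theta'}]\big(\operatorname{tr}V^\theta\cdot\mathcal R\phi_0/c\big).$$
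Only $\theta'\succeq\theta$ occur, and $m_\theta=1$. By (5.3), and by Proposition 3.2.1 applied to $h_\theta$,
$$m_{\theta'}=v^{\langle2\rho,\theta'-\theta\rangle}\,\mathrm{ic}_\theta(t^{\theta'})+O(v).$$
When $t^{\theta'}$ lies in $\overline{\mathrm{Gr}}^\theta$, the exponent is the codimension of its orbit. The support condition therefore gives $m_{\theta'}=O(v)$ for $\theta'\ne\theta$. Now
$$\mathcal R\phi_\theta=\operatorname{tr}V^\theta\cdot\mathcal R\phi_0-\sum_{\theta'\succ\theta}m_{\theta'}\mathcal R\phi_{\theta'}.$$
By Corollary 3.4.2(1), the assertion for the coefficient of $e^\lambda$ follows by induction on $\operatorname{len}(\lambda-\theta)$. ∎

### 5.4. Proof of Theorems 1.1.1–1.1.3

Put
$$E=V^+_{X^\bullet}\oplus\bigoplus_{\theta\in\mathcal D_{\rm sat}}V^\theta(\tfrac12)\,u^{\operatorname{len}\theta-1}.$$
This is a permutation representation twisted by $(\frac12)$, so $E=(\mathbb DE)(1)$. By Proposition 3.4.1 and Lemma 2.1.1(3),
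$$\Psi=\sum_{\theta\in\mathfrak c_X^-}v^{\operatorname{len}\theta}\Psi(x_0t^\theta)\,\phi_\theta.$$
Proposition 4.3.2, (5.3) and Lemma 5.3.1 then give
$$\mathcal R\Psi=1+\operatorname{tr}E+O(v^2).$$
Since $E=O(v)$ and $\check{\mathfrak n}(1)=O(v^2)$, it follows from (5.2) that $\operatorname{Sym}(L-E)=1+O(v^2)$. By induction on degree, $L-E=O(v^2)$.

Thus every eigenvalue $a$ of $L-E$ satisfies $|a|\le q^{-1}$. By Proposition 5.2.1, $q^{-1}a^{-1}$ is also an eigenvalue, and it has absolute value at least $1$. So there are no eigenvalues, and
$$L=E.$$
Setting $u=v$ in (5.2) gives (1.2), with the $V_X^+$ of Theorem 1.1.2.

By (5.3), the representation $V^+_{X^\bullet}$ is determined by counting arcs in the stack $X^\bullet/B$. This stack is unaffected by the choice of embedding, or by passing to a torus cover with the correspondingly enlarged group. This completes the proof of Theorem 1.1.2.

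The character of $V^+_{X^\bullet}$ is $\chi^+$, so Theorem 1.1.3 follows from Proposition 2.2.1.

Finally, under the hypothesis of Theorem 1.1.1, every element of $\mathfrak c_X$ is $\succeq0$. Hence $\mathcal D_{\rm sat}$ is empty and $V_X^+=V^+_{X^\bullet}$. Property (5) holds by construction. Properties (2) and (3) follow from Theorem 1.1.3. Properties (1) and (4) follow from Proposition 2.2.1, since $\mathbb Z^{\mathcal D}\to\check\Lambda$ is injective. ∎
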